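\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{remark}{\sc Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathcal Q}
\def\HH{\mathcal H}
\def\y{\mathbf y}
\def\e{\epsilon}
\newcommand\dist{\operatorname{dist}}

\title[Hausdorff measure in uniform approximation]
{A Jarn\'ik-type theorem for uniform Diophantine approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dirichlet's theorem gives rise to two approximation problems, an asymptotic one and a uniform one. Hausdorff measures in the first are described by Jarn\'ik's theorem of 1931. In the second, the sets of singular vectors in $\R^d$, $d\ge2$, obtained by improving Dirichlet's theorem by less than a power all have dimension $s=d^2/(d+1)$, and their Hausdorff measures have remained undetermined.

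We prove a zero-infinity law for the set of vectors which are uniformly approximable to order $O(\psi)$. It holds for every continuous $\psi$ with $Q\psi(Q)^d$ decreasing to zero and for every dimension function $f(r)\le r^s$. The criterion is the positivity of a lower limit rather than the divergence of a series. For $\psi(Q)=cQ^{-1/d}(\log Q)^{-\gamma}$, the $s$-dimensional measure drops from infinity to zero at $\gamma=1/2$ if $d=2$, and at $\gamma=1/(2d)$ if $d\ge3$. At the critical exponent it is zero for small $c$ and infinite for large $c$.
\end{abstract}

\maketitle

\section{Asymptotic approximation vs uniform approximation}

Let $\|\cdot\|$ be the Euclidean distance to $\Z^d$. By Dirichlet's theorem, every $\theta\in\R^d$ satisfies
\begin{equation}\label{dir}
\min_{1\le q\le Q}\|q\theta\|\ll Q^{-1/d}\quad\text{for all }Q\ge1.
\end{equation}
One may ask for a better bound infinitely often, or for all large $Q$.

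\subsection{Asymptotic approximation}
The first question leads to the limsup set
$$W(\psi)=\{\theta\in\R^d:\|q\theta\|\le\psi(q)\text{ for infinitely many }q\},$$
whose size is decided by a series.

\begin{theorem}[Jarn\'ik \cite{Ja}, see also \cite{BDV}]\label{jar}
Let $\psi$ be non-increasing and let $f$ be a dimension function such that $r^{-d}f(r)$ increases to infinity as $r\to0$. Then $\HH^f(W(\psi))$ is zero if $\sum_q q^df(\psi(q)/q)$ converges, and infinite otherwise.
\end{theorem}

This theorem distinguishes between sets of the same dimension, such as those given by two functions which differ by a power of $\log q$.

\subsection{Uniform approximation}
The second question leads to the sets
$$D(\psi)=\Big\{\theta\in\R^d:\min_{1\le q\le Q}\|q\theta\|\le\psi(Q)\text{ for all large }Q\Big\},\qquad
U(\psi)=\bigcup_{c>0}D(c\psi).$$
So $U(\psi)$ consists of the vectors for which the right side of (\ref{dir}) can be replaced by $O_\theta(\psi(Q))$, and it does not depend on the norm. When $Q\psi(Q)^d\to0$, its elements are singular vectors in the sense of Khintchine. For $d=1$ these are just the rationals, so we assume $d\ge2$ and write
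$$s=\frac{d^2}{d+1}.$$

\subsection{Current situation}

\subsubsection{Known results on dimension}
\begin{itemize}
\item Cheung \cite{Ch} (2011), Cheung \& Chevallier \cite{CC} (2016): the singular vectors have dimension $s$; bounds for the dimension of $D(cQ^{-1/d})$ with $c$ small.
\item Bugeaud, Cheung \& Chevallier \cite{BCC} (2019): dimension results for power functions $\psi$ in the plane.
\item Kadyrov, Kleinbock, Lindenstrauss \& Margulis \cite{KKLM} (2017), Das, Fishman, Simmons \& Urba\'nski \cite{DFSU} (2024): the dimension of singular matrices. By \cite{DFSU}, the union of the sets $D(Q^{-\omega})$, $\omega>1/d$, already has dimension $s$.
\item Yang \cite{Y} (2026): dimension for weighted approximation in the plane, with improvements of order $\exp(-\mu(\log Q)^\nu)$.
\item Yang \& Zhu \cite{YZ} (2026): the rate of convergence of the dimension of $D(cQ^{-1/d})$, and of its weighted analogues, as $c\to0$.
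\end{itemize}

\subsubsection{Known results on measure}
\begin{itemize}
\item Kleinbock \& Wadleigh \cite{KW} (2018), Str\"ombergsson \& Yu \cite{SY} (2026): Lebesgue measure, for $\psi$ close to Dirichlet's function.
\item Hussain, Kleinbock, Wadleigh \& Wang \cite{HKWW} (2018), Kim \& Kim \cite{KK} (2022): Hausdorff measure of the {\em complement} of $D(\psi)$, for $d=1$ and for affine forms respectively.
\end{itemize}

Thus $D(\psi)$ has dimension $s$ whenever $Q\psi(Q)^d$ tends to zero more slowly than any power of $Q$, and dimension cannot tell these sets apart. The measure results above rest on the complement being a limsup set, and they give nothing about the size of the null set $D(\psi)$. The problem of passing from dimension to Hausdorff measures and exact dimension functions, for sets of singular type, is raised in \cite[Section 5]{DFSU}. Our aim is to find the counterpart of Theorem \ref{jar} for $U(\psi)$ in the critical dimension.

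\subsection{Notation}
\begin{itemize}
\item A dimension function $f$ is continuous and increasing, with $f(r)\to0$ as $r\to0$.
\item $\HH^f$, $\HH^f_\infty$: Hausdorff measure and content, defined by sums $\sum f(r_i)$ over covers by balls of radii $r_i$. They have the same null sets. For $f(r)=r^s$ we write $\HH^s$, $\HH^s_\infty$.
\item $\ll$, $\asymp$: the implied constants depend only on $d$, unless stated otherwise.
\item $a\sim A$: $A/2<a\le A$. A dyadic parameter runs over the integer powers of $2$.
\item $\lambda_i(\Lambda)$: the successive minima of a lattice for the Euclidean norm $|\cdot|$.
\item $\rho(t)=e^{-(1+1/d)t}$, so that $\rho(t)^s=e^{-dt}$.
\end{itemize}

\section{A zero-infinity law for uniform approximation}

\subsection{Framework}
Let $\psi:[1,\infty)\to(0,\infty)$ be such that
$$\e(Q):=Q\psi(Q)^d$$
is continuous, non-increasing and tends to zero. Put
$$\eta(t)=\begin{cases}\e(e^t)^{1/2},&d=2,\\ \e(e^t),&d\ge3,\end{cases}\qquad I(t)=\int_0^t\eta(u)\,du.$$
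Let $f$ be a dimension function with $f(r)\le r^s$, and define $g\ge0$ by
$$f(\rho(t))=\rho(t)^se^{-g(t)}.$$
The role of Jarn\'ik's series is taken by the quantity
$$\Gamma(\psi,f)=\liminf_{t\to\infty}\frac{I(t)}{g(t)+1/\eta(t)}.$$

\subsection{Main results}

\begin{theorem}[Zero-infinity law]\label{t1}
For every ball $B\subset\R^d$,
$$\HH^f(B\cap U(\psi))=\begin{cases}0,&\text{if }\Gamma(\psi,f)=0,\\ \infty,&\text{if }\Gamma(\psi,f)>0.\end{cases}$$
In particular, $\HH^s(U(\psi))=0$ if and only if $\ \liminf_{t\to\infty}\eta(t)\int_0^t\eta(u)\,du=0$.
\end{theorem}

\begin{theorem}[Fixed constant]\label{t2}
There are constants $0<c_d<C_d$, depending only on $d$, with the following properties.
\begin{itemize}
\item[(i)] If $\Gamma(\psi,f)<c_d$, then $\HH^f(D(\psi))=0$.
\item[(ii)] If $\Gamma(\psi,f)>C_d$, then for every ball $B$ the $\HH^f$-measure of $B\cap D(\psi)$ is infinite, and is not $\sigma$-finite.
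\end{itemize}
\end{theorem}

Replacing $\psi$ by $c\psi$ multiplies $\eta$ by a constant $a$, equal to $c$ or $c^d$. It therefore multiplies $\Gamma$ by a factor between $a$ and $a^2$. Hence Theorem \ref{t1} follows from Theorem \ref{t2}.

\begin{remark}
When $0<\Gamma(\psi,f)<\infty$, the measure of $D(c\psi)$ is zero for small $c$ and infinite for large $c$. So no criterion which ignores constant factors can decide the measure of $D(\psi)$ itself. We do not locate the value of $c$ at which the change occurs. Nor do we treat dimension functions larger than $r^s$.
\end{remark}

\begin{remark}
The lattices attached to rational points, the grouping of best approximations into runs, and the use of trees of rational points are due to Cheung \cite{Ch} and Cheung \& Chevallier \cite{CC}. For constant $\e$, sums like the one in Proposition \ref{p1} underlie the dimension bounds of \cite{Ch,CC,YZ}. Exits from rational hyperplanes, and the distinction between $d=2$ and $d\ge3$, also appear in \cite{YZ}. Putting many sublevels of equal weight into one level of a Cantor set is the device which gives infinite measure for limsup sets in \cite{BV,WW}. Apart from basic geometry of numbers, all the estimates we need are proved below.
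\end{remark}

\section{Geometric interpretation of the criterion}

This section is only an explanation, and is not used in the proofs.

A best approximation with denominator $q=e^t$ confines $\theta$ to a ball of radius $\rho(t)$, whose $s$-volume is $q^{-d}$. We cut the sequence of best approximations of $\theta\in D(\psi)$ into cycles, and say that a cycle has length $T$ if it multiplies the denominator by $e^T$. Two effects compete.

\begin{itemize}
\item {\em Gain.} Replace a ball by the balls reached from it in one cycle of length at most $T$. This multiplies the $s$-volume by about $\eta T$, or $(\eta T)^2$ if $d=2$. So the volume grows only if cycles of length about $1/\eta$ are allowed, and then it grows by a constant factor per cycle. By time $t$ the logarithm of the total gain is of order $I(t)$.

\item {\em Loss.} In the middle of a cycle of length $T$, the point $\theta$ lies in a very small ball or in a very thin rectangle along a rational hyperplane. Covering at that moment saves a factor which is exponential in $T$, hence exponential in $1/\eta(t)$.
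\end{itemize}

The dimension function saves a further factor $e^{-g(t)}$, and $\Gamma$ compares the gain with the two savings. For a limsup set one can wait between two levels until any earlier loss is absorbed. A uniform condition leaves no time to wait, and this is why $1/\eta$ enters the criterion.

\section{Lattices and best approximations}

\subsection{Counting lattice points}
We use the following standard facts \cite{Ca}. A lattice $\Lambda$ of rank $m$ satisfies $\lambda_1\cdots\lambda_m\asymp\det\Lambda$ and has a fundamental domain of diameter $\ll\lambda_m$. The number of its points in any ball of radius $R$ is
\begin{equation}\label{count}
\ll\prod_{i=1}^m\max\{1,R/\lambda_i\}.
\end{equation}
Let $\Lambda\subset\R^d$ have rank $d$. The {\em spacing} $\Delta$ of a hyperplane $F$ spanned by lattice vectors is the distance from $F$ to $\Lambda\setminus F$. Thus $\det(\Lambda\cap F)=\det\Lambda/\Delta$. Always $\Delta\le\lambda_d$, and some $F$ has $\Delta\gg\lambda_d$.

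Assume now that $\det\Lambda=1$. For a primitive $\alpha\in\Lambda$, let $\sigma(\alpha)$ be the distance from the line $\R\alpha$ to $\Lambda\setminus\R\alpha$, and put
$$u(\alpha)=|\alpha|\,\sigma(\alpha)^{d-1}.$$
The projection of $\Lambda$ to $\alpha^\perp$ has covolume $1/|\alpha|$. So $u(\alpha)\ll1$, and $u(\alpha)=1$ if $d=2$.

\begin{lemma}\label{l1}
Let $d\ge3$, $\det\Lambda=1$, and let $F$ have spacing $\Delta\gg\lambda_d$. Let $\alpha$ range over the primitive vectors of $\Lambda\setminus F$. Then for $A,\sigma,u>0$ and $T\ge1$,
\begin{gather}
\sharp\{\alpha:|\alpha|\sim A,\ \sigma(\alpha)\le\sigma\}\ll A^d\big(A\sigma^{d-1}+(\sigma/\lambda_1)^{1/2}\big),\label{e1}\\
\sum_{|\alpha|\le e^T,\ u(\alpha)\sim u}|\alpha|^{-d}\ll1+Tu.\label{e2}
\end{gather}
\end{lemma}

\begin{proof}
We may assume $A\ge\Delta\gg1$. Since there are $\ll A^d$ lattice points of length at most $A$, we may also assume $k_0:=(\lambda_1/\sigma)^{1/2}\ge1$.

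For $\alpha$ counted in (\ref{e1}), let $M$ be the lattice generated by $\alpha$ and a point of $\Lambda$ at distance $\sigma(\alpha)$ from $\R\alpha$. Then $\det M\le A\sigma$. Let $\beta,\gamma$ be a basis realizing the minima of $M$, with $|\beta|\le|\gamma|$. As $M\not\subset F$ and $\sigma(\alpha)\ll1$, we have $\Delta\le|\gamma|\ll A$. Let $E$ be the span of the vectors of $\Lambda$ shorter than $\min\{\lambda_{d-1},\Delta\}$. Then $E\subset F$ and $\dim E\le d-2$.

Case (1). $\beta\notin E$. Let $|\beta|\sim B_1$ and $|\gamma|\sim B_2$, with $B_1\le B_2$ dyadic. Then $B_1\gg\lambda_{d-1}$ and $B_2\gg\lambda_d$. By (\ref{count}) there are $\ll B_1^{d-1}(B_1+\lambda_d)B_2^d$ pairs of lattice vectors of lengths at most $B_1$ and $2B_2$. Each $M$ has at least $B_2/B_1$ bases $(\beta,\gamma+k\beta)$ among these pairs, and it contains $\ll A^2/(B_1B_2)$ points of length at most $A$. So the number of $\alpha$ is
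$$\ll A^2(B_1B_2)^{d-1}\,\frac{B_1+\lambda_d}{B_2}.$$
For a fixed value of $B_1B_2$ the last factor has a bounded sum. Since $B_1B_2\ll A\sigma$, the total is $\ll A^{d+1}\sigma^{d-1}$.

Case (2). $\beta\in E$. Write $\alpha=j\beta+k\gamma$, where $k\ne0$ and $\gamma\notin F$. Then
$$\lambda_1\dist(\alpha,F)\le|\alpha\wedge\beta|=|k|\det M\le|k|A\sigma.$$
If $|k|\le k_0$, this gives $\Delta\le\dist(\alpha,F)\le A/k_0$. So $\alpha$ lies in a fixed box of volume $\ll A^d/k_0$ with all sides $\gg\lambda_d$, and there are $\ll A^d/k_0$ such $\alpha$.

Now fix $k$ with $|k|>k_0$. Denote by a bar the projection to $E^\perp$, a space of dimension $m\ge2$. Then $\bar\alpha=k\bar\gamma$ and $\Delta\le|\bar\gamma|\le A/|k|$. So there are $\ll(A/|k|)^m/\det\bar\Lambda$ choices of $\bar\alpha$, and each has $\ll A^{d-m}/\det(\Lambda\cap E)$ lifts of length at most $A$. The product is $\ll A^dk^{-2}$, and its sum over $|k|>k_0$ is $\ll A^d/k_0$. This proves (\ref{e1}).

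For (\ref{e2}), note that $\sigma(\alpha)\ll\lambda_1$. Indeed $\sigma(\alpha)\le\lambda_1$ unless $\alpha$ is a shortest vector, in which case $\lambda_1\ge\Delta\gg1\gg\sigma(\alpha)$. If $|\alpha|\sim A$ and $u(\alpha)\sim u$, then $\sigma(\alpha)\asymp\sigma_A:=(u/A)^{1/(d-1)}$. So only dyadic $A$ with $\sigma_A\ll\lambda_1$ occur, and there are $\ll T$ of them. By (\ref{e1}) each contributes $\ll u+(\sigma_A/\lambda_1)^{1/2}$, and the second terms form a bounded geometric series.
\end{proof}

\begin{lemma}\label{l2}
There are $c_1>0$ and $C_1\ge1$, depending only on $d\ge2$, such that the following holds. If $\det\Lambda=1$ and $A\ge C_1\lambda_1^{1-d}$, then there are $\gg A^d$ primitive $\alpha\in\Lambda$ with $|\alpha|\sim A$ and $u(\alpha)\ge c_1$.
\end{lemma}

\begin{proof}
Choose $F$ with $\Delta\asymp\lambda_d$, and note that $\lambda_d\ll\lambda_1^{1-d}$. For $R\ge\Delta$ the shell $|\alpha|\sim R$ contains $\omega R^d+O(R^{d-1}\lambda_d)$ lattice points, where $\omega R^d$ is its volume. For $R=A$, only $O(A^{d-1}\lambda_d)$ of them lie in $F$. A non-primitive one outside $F$ is divisible by a prime $p\le A/\Delta$. As $\sum_pp^{-2}<1/2$, the number of these is at most
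$$\tfrac12\omega A^d+O\big(A^{d-1}\lambda_d\log(A/\Delta)\big).$$
So for $C_1$ large the shell has at least $\omega A^d/4$ primitive vectors outside $F$. This suffices if $d=2$. If $d\ge3$, apply (\ref{e1}) with $\sigma=(2c_1/A)^{1/(d-1)}\le(2c_1)^{1/(d-1)}\lambda_1$. For $c_1$ small, at most $\omega A^d/8$ of these vectors have $u(\alpha)<c_1$.
\end{proof}

\subsection{Rational points, planes and hyperplanes}
Write vectors of $\R^{d+1}$ as $z=(p_z,q_z)$, and put $\pi_\theta(z)=p_z-q_z\theta$. Let $\Q$ be the set of primitive $x\in\Z^{d+1}$ with $q_x>0$. For $x\in\Q$ put
$$\hat x=p_x/q_x,\qquad t_x=\log q_x,\qquad \pi_x=\pi_{\hat x},\qquad\Lambda_x=\pi_x(\Z^{d+1}).$$
The lattice $\Lambda_x$ has covolume $1/q_x$, so $\widehat\Lambda_x=q_x^{1/d}\Lambda_x$ has covolume $1$. The fibres of $\pi_x$ on $\Z^{d+1}$ are the cosets of $\Z x$, and $|\pi_x(y)|=q_y|\hat x-\hat y|$ for $y\in\Q$.

By a {\em plane} we mean a rational two-dimensional subspace $H\subset\R^{d+1}$ meeting $\Q$. Put $|H|=|q_yp_z-q_zp_y|$, where $y,z$ is any basis of $H\cap\Z^{d+1}$. For $x\in H\cap\Q$, the line $\ell_H=\pi_x(H)$ does not depend on $x$, and $\Lambda_x\cap\ell_H$ is generated by a vector $\alpha$ of length $|H|/q_x$. Conversely, each primitive $\alpha\in\Lambda_x$ defines a plane $\pi_x^{-1}(\R\alpha)$.

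The distance $\sigma_H$ from $\ell_H$ to $\Lambda_x\setminus\ell_H$ is also independent of $x\in H\cap\Q$, since the maps $\pi_x$ agree modulo $\ell_H$. We put
$$u_H=|H|\sigma_H^{d-1}.$$
This is the number $u(q_x^{1/d}\alpha)$ for the lattice $\widehat\Lambda_x$.

Finally, let $L=\{z:a\cdot p_z+bq_z=0\}$ be a rational hyperplane, with $(a,b)\in\Z^{d+1}$ primitive. For $x\in L\cap\Q$ we have $a\cdot\pi_x(z)=a\cdot p_z+bq_z$. So the spacing of $\pi_x(L)$ in $\Lambda_x$ is $\Delta_L=1/|a|$, again independently of $x$.

\begin{lemma}\label{l3}
Let $x\in L\cap\Q$, $\lambda=\lambda_1(\Lambda_x)$ and $T\ge1$. The sum of $q_w^{-d}$ over all $w\in L\cap\Q$ with $q_x\le q_w\le e^Tq_x$ and $|\hat w-\hat x|\le4\lambda/q_x$ is
$$\ll q_x^{-d}+T\Delta_L(\lambda/q_x)^{d-1}.$$
\end{lemma}

\begin{proof}
If $q_w\sim Mq_x$, then $\pi_x(w)$ has length at most $4M\lambda$ and lies in a sublattice of $\Lambda_x$ of rank $d-1$ and covolume $1/(q_x\Delta_L)$. Each value is taken at most $M$ times. By (\ref{count}) there are $\ll M(M^{d-2}+M^{d-1}\lambda^{d-1}q_x\Delta_L)$ such $w$. Multiply by $(Mq_x)^{-d}$ and sum over dyadic $M$.
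\end{proof}

\subsection{Best approximations}
Let $\theta\notin\mathbb Q^d$. Let $q_1<q_2<\cdots$ be the integers at which $\|q\theta\|$ reaches a new minimum, let $r_j=\|q_j\theta\|$, and choose $x_j=(p_j,q_j)\in\Q$ with $|\pi_\theta(x_j)|=r_j$. If $r_j\le1$, then
\begin{equation}\label{best}
|\pi_\theta(z)|\ge r_j\quad\text{for all nonzero }z\in\Z^{d+1}\text{ with }|q_z|<q_{j+1}.
\end{equation}
Most of the next lemma can be found in \cite{Ch,CC}.

\begin{lemma}\label{l4}
Let $r_j\le1$ and let $H$ be the plane spanned by $x_j,x_{j+1}$.
\begin{itemize}
\item[(a)] The vectors $x_j,x_{j+1}$ form a basis of $H\cap\Z^{d+1}$.
\item[(b)] $r_j/2\le\lambda_1(\Lambda_{x_{j+1}})\le|H|/q_{j+1}\le2r_j$, and $|H|/q_{j+1}\ll\sigma_H$.
\item[(c)] $r_j\le2\lambda_1(\Lambda_{x_j})$, and for $m\ge j$,
$$|\hat x_m-\hat x_j|\le2r_j/q_j,\qquad\lambda_d(\Lambda_{x_m})\le5\lambda_d(\Lambda_{x_j}).$$
\end{itemize}
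\end{lemma}

\begin{proof}
By (\ref{best}), the triangle $0,x_j,x_{j+1}$ has no integer points besides its vertices. This gives (a).

Let $x$ be $x_j$ or $x_{j+1}$. A nonzero $\beta\in\Lambda_x$ equals $\pi_x(z)$ for an integer vector $z$ with $|q_z|\le q_x/2$. So $r_j\le|\pi_\theta(z)|\le|\beta|+r_j/2$, which gives the first inequalities of (b) and (c). Next, $|\hat x_m-\hat x_j|\le r_j/q_j+r_m/q_m\le2r_j/q_j$. Hence $|H|/q_{j+1}=|\pi_{x_{j+1}}(x_j)|\le2r_j$. Two independent vectors of a lattice span an area $\gg\lambda_1^2$, so $\sigma_H|H|/q_{j+1}\gg(|H|/q_{j+1})^2$. This completes (b).

Finally, lift $d$ independent vectors of $\Lambda_{x_j}$ of length at most $\lambda_d(\Lambda_{x_j})$ to integer vectors with last coordinate in $[0,q_j)$. Together with $x_j$ they span $\R^{d+1}$. The images of these $d+1$ vectors under $\pi_{x_m}$ span $\R^d$ and have length at most $\lambda_d(\Lambda_{x_j})+2r_j\le5\lambda_d(\Lambda_{x_j})$.
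\end{proof}

\section{Cycles of best approximations}

\subsection{States and cycles}
Call $\theta$ {\em totally irrational} if it lies in no rational affine hyperplane. Since $\hat x_j\to\theta$, every run of consecutive best approximations of such a point inside a proper rational subspace is finite. If $\theta\in D(\psi)$, then letting $Q$ increase to $q_{j+1}$ gives
\begin{equation}\label{unif}
r_j\le\psi(q_{j+1})
\end{equation}
for all large $j$. In this section and the next we consider only denominators so large that $\eta$ is below a small constant depending on $d$. In particular $\e\le1$, and (\ref{unif}) implies
\begin{equation}\label{ball}
|\theta-\hat x_j|\le q_j^{-1}q_{j+1}^{-1/d}\le\rho(t_{x_j}).
\end{equation}

Let $c_0>0$ be a sufficiently small constant depending on $d$. For each $z\in\Q$ fix a rational hyperplane $L(z)\ni z$ with $\Delta_{L(z)}\ge5c_0\lambda_d(\Lambda_z)$. A {\em state} is a pair $\y=(y,L)$, where $y\in\Q$ and $L\ni y$ is a rational hyperplane with
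$$\Delta_L\ge c_0\lambda_d(\Lambda_y).$$
Let $D_\y$ be the set of totally irrational $\theta$ such that, for some $n$, we have $x_n=y$, $x_{n+1}\notin L$, and (\ref{unif}) holds for all $j\ge n$.

By Lemma \ref{l4}(c), the last term of the run in $L(x_j)$ which starts at $x_j$ forms a state together with $L(x_j)$. Hence the countably many sets $D_\y$ cover the totally irrational points of $D(\psi)$.

The {\em cycle} of a point $\theta\in D_\y$ consists of two runs.
\begin{itemize}
\item Let $H$ be the plane spanned by $x_n,x_{n+1}$. The first run consists of $x_{n+1},x_{n+2},\dots$ for as long as they stay in $H$. Let $z$ be its last term.
\item Put $L'=L(z)$ if $d\ge3$, and $L'=H$ if $d=2$. The second run consists of $z$ and the following terms for as long as they stay in $L'$. Let $w$ be its last term.
\end{itemize}
Then $(w,L')$ is a state and $\theta\in D_{(w,L')}$. For $d\ge3$ this was just observed. For $d=2$ we have $w=z$, and $\Delta_H=1/|H|\gg\lambda_2(\Lambda_z)$ by Lemma \ref{l4}(b). We call $(w,L')$ a {\em successor} of $\y$, and $t_w-t_y$ the {\em length} of the cycle.

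Let $\mathcal P(\y)$ be the set of all pairs of the following two kinds, as $\theta$ ranges over $D_\y$: the pairs $(x,x)$ with $x$ in the first run, and the pairs $(z,x)$ with $x$ in the second run. Since $y$ and $z$ determine $L'$, different successors give different pairs.

\subsection{The weight of the cycles}

\begin{proposition}\label{p1}
Let $\y=(y,L)$ be a state, $\eta=\eta(t_y)$ and $T\ge1$. Then
$$\sum_{(z,w)\in\mathcal P(\y),\ q_w\le e^Tq_y}q_w^{-d}\ll(\eta T+\eta^2T^2)\,q_y^{-d}.$$
\end{proposition}

\begin{proof}
Write $\e=\e(q_y)$ and $\kappa=1/(d-1)$. If $j\ge n$ and $x_j,x_{j+1}$ span the plane $H'$, then Lemma \ref{l4}(b) and (\ref{unif}) give
\begin{equation}\label{low}
q_{j+1}^{d-1}\gg\frac{|H'|^d}{\min\{\e,u_{H'}\}}.
\end{equation}

{\em Step 1. The first run.} The vector $\alpha=\pi_y(x_{n+1})$ is primitive in $\Lambda_y$, lies outside $\pi_y(L)$, and determines $H$. Fix $\alpha$ and put
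$$A=q_y^{1/d}|\alpha|\gg1,\quad u=u_H,\quad v=\min\{\e,u\},\quad R=(|H|^d/v)^\kappa=q_y(A^d/v)^\kappa.$$
By (\ref{low}), $q_{n+1}\gg R$. Let $z$ be a term of the first run with $q_z\le e^Tq_y$, and let $q_z\sim NR$ with $N$ dyadic. Then $N\gg1$ and $A,N\ll e^T$. We have $\pi_y(z)=a\alpha$ for a nonzero integer $a$. By Lemma \ref{l4},
$$|a||\alpha|=q_z|\hat z-\hat y|\le2q_zr_n/q_y\le4q_z|\alpha|/q_{n+1},$$
so $|a|\ll N$. Each $a$ determines $z$ modulo $\Z y$. So there are $\ll N^2R/q_y$ such $z$, and
\begin{equation}\label{first}
\sum_{q_z\sim NR}q_z^{-d}\ll N^{2-d}\,vA^{-d}q_y^{-d}.
\end{equation}
Since $A\gg\lambda_d(\widehat\Lambda_y)$, (\ref{count}) gives $\sum_\alpha A^{-d}\ll T$. If $d=2$, summing (\ref{first}) over $N$ and $\alpha$ gives $\e T^2q_y^{-2}$, as required. From now on let $d\ge3$.

{\em Step 2. The second run.} Fix $z$ as above. We claim that
\begin{equation}\label{second}
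\sum_{w:\,(z,w)\in\mathcal P(\y),\ q_w\le e^Tq_y}(q_z/q_w)^d\ll1+TN^{1/2}(v/u)^{5/4}.
\end{equation}
By Lemma \ref{l4}(c), Lemma \ref{l3} applies with $x=z$ and $L=L'$. As $\Delta_{L'}\lambda_1(\Lambda_z)^{d-1}\ll1/q_z$, the left side of (\ref{second}) is $\ll T$. This proves the claim when $u\le\e$.

So let $u>\e=v$. Denote by $\lambda_i$ the minima of $\widehat\Lambda_z$, and put $\sigma=q_z^{1/d}\sigma_H$. Since $z$ and the term before it span $H$, Lemma \ref{l4}(b) gives $\lambda_1\asymp|H|q_z^{1/d-1}$ and $\lambda_1\ll\sigma\le\lambda_2$. Hence
\begin{equation}\label{shape}
\lambda_d\ll\frac1{\lambda_1\sigma^{d-2}}\asymp\frac\sigma u,\qquad\sigma^d\asymp Nu^{1+\kappa}\e^{-\kappa}.
\end{equation}

If $w\ne z$, the best approximation $z'$ following $z$ lies in $L'\setminus H$. Put
$$\beta=q_z^{1/d}\pi_z(z'),\qquad M=q_{z'}/q_z>1.$$
Then $\beta\in\widehat\Lambda_z\cap\pi_z(L')$ and $|\beta|\ge\sigma$. By (\ref{count}) and (\ref{shape}), the number of such $\beta$ with $|\beta|\le B$ is $\ll B^{d-1}\sigma/u$. For a given $\beta$, the number $M$ determines $z'$ and lies in a fixed coset of $\Z$. By (\ref{low}), $M^{d-1}\gg|\beta|^d/\e$. Moreover,
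$$\lambda_1(\Lambda_{z'})\le|\pi_{z'}(z)|=q_z^{-1/d}|\beta|/M,\qquad\Delta_{L'}\le q_z^{-1/d}\lambda_d.$$
Now apply Lemma \ref{l3} with $x=z'$. The terms of (\ref{second}) with $w\ne z$ contribute
\begin{align*}
&\ll\sum_\beta\sum_M\big(M^{-d}+T\lambda_d|\beta|^{d-1}M^{2-2d}\big)\\
&\ll\sum_{B\ge\sigma\text{ dyadic}}\frac{B^{d-1}\sigma}{u}\Big(\frac{\e}{B^d}+T\,\frac\sigma u\,B^{d-1}\Big(\frac{\e}{B^d}\Big)^{2-\kappa}\Big)\\
&\ll\frac\e u+T\,\frac{\e^{2-\kappa}\sigma^{1+\kappa}}{u^2}
\ \ll\ 1+TN^\kappa\Big(\frac\e u\Big)^{2-\kappa-\kappa^2}.
\end{align*}
Here we used $d\kappa=1+\kappa$, so that the powers of $B$ in the sum are $B^{-1}$ and $B^{\kappa-1}$, and then (\ref{shape}). Since $\kappa\le1/2$, the claim follows.

{\em Step 3. Summation.} Multiply (\ref{first}) by (\ref{second}). The sum over $N$ converges because $d\ge3$. So $q_y^d$ times the sum in the proposition is
$$\ll\sum_\alpha A^{-d}v\big(1+T(v/u)^{5/4}\big)\ll\e T+\e T\sum_\alpha A^{-d}\min\Big\{\frac u\e,\Big(\frac\e u\Big)^{5/4}\Big\}.$$
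Apply (\ref{e2}) to $\widehat\Lambda_y$ and $F=\pi_y(L)$. The last sum is
$$\ll\sum_{u\text{ dyadic}}(1+Tu)\min\Big\{\frac u\e,\Big(\frac\e u\Big)^{5/4}\Big\}\ll1+\e T.$$
As $\eta=\e$, this completes the proof.
\end{proof}

\subsection{Covering the long cycles}

\begin{proposition}\label{p2}
For $T\ge1$, the set of $\theta\in D_\y$ whose cycle has length greater than $T$ has $\HH^s_\infty$-content $\ll T^2e^{-T/(3d)}q_y^{-d}$.
\end{proposition}

\begin{proof}
Put $M=e^{T/3}$ and $x=x_{n+1}$, and let $z,w$ be the last terms of the two runs. One of the ratios $q_x/q_y$, $q_z/q_x$, $q_w/q_z$ exceeds $M$. Consider the first which does.

If it is $q_x/q_y$, then (\ref{ball}) puts $\theta$ in the ball $B(\hat y,M^{-1/d}\rho(t_y))$, whose $s$-volume is at most $M^{-1/d}q_y^{-d}$.

In the other two cases put $x^*=x$ and $x^*=z$ respectively, and let $r=\rho(t_{x^*})$. By (\ref{ball}), $\theta$ is within $r$ of $\hat x^*$, and within $rM^{-1-1/d}$ of $\hat z$ or $\hat w$ respectively. The point $\hat z$ lies on the line through $\hat y$ and $\hat x$, and $\hat w$ lies on the affine hyperplane given by $L'$. So $\theta$ lies in a rectangle, determined in each case by $x^*$, with $d-1$ sides $\ll r$ and one side $\ll rM^{-1-1/d}$. Cover it by balls of radius $rM^{-1-1/d}$. Their total $s$-volume is
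$$\ll M^{(d^2-1)/d}\cdot M^{-d}q_{x^*}^{-d}=M^{-1/d}q_{x^*}^{-d}.$$
Since $(x^*,x^*)\in\mathcal P(\y)$ and $q_{x^*}\le e^Tq_y$, Proposition \ref{p1} bounds the sum of $q_{x^*}^{-d}$ by $O(T^2q_y^{-d})$.
\end{proof}

\section{Proof: zero measure}

We first bound the loss and the gain described in Section 3.

\subsection{Content of a state}

\begin{lemma}\label{l5}
There is $c_2>0$, depending only on $d$, such that for all large $\tau$ and every state $\y$ with $t_y\ge\tau$,
$$\HH^s_\infty(D_\y)\ll e^{-c_2/\eta(\tau)}q_y^{-d}.$$
\end{lemma}

\begin{proof}
Let $T=c/\eta(\tau)$, with $c$ a small constant, and call $q_y^{-d}$ the weight of the state $\y$. By Proposition \ref{p1}, for every state with $t_y\ge\tau$, the successors reached by cycles of length at most $T$ have total weight at most half of its weight. So the states reached from $\y$ by $k$ such cycles have total weight at most $2^{-k}q_y^{-d}$.

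By (\ref{ball}), the points all of whose successive cycles have length at most $T$ therefore have content zero. By Proposition \ref{p2}, the remaining points have content $\ll\sum_{k\ge0}2^{-k}T^2e^{-T/(3d)}q_y^{-d}$.
\end{proof}

\subsection{Growth of the total weight}
Fix a state $\y_0$. Let $\mathcal S(\tau)$ be the set of states $\y$ with $t_y\le\tau$ which are reached from $\y_0$ by passing to a successor $k\ge0$ times.

\begin{lemma}\label{l6}
There is $m\ge3$, depending only on $d$, such that
$$Z(\tau):=\sum_{\y\in\mathcal S(\tau)}q_y^{-d}\le2\eta(\tau)^{-m}e^{mI(\tau)}.$$
\end{lemma}

\begin{proof}
Put $V(t)=\eta(t)e^{-I(t)}$. With $\eta=\eta(t)$ and $\xi=\eta(t+T)/\eta\le1$, we have
$$\frac{V(t+T)}{V(t)}\le\xi e^{-\xi\eta T}\le\frac{\xi}{1+\xi\eta T}\le\frac1{1+\eta T}.$$
For a state $\y$, take $t=t_y$ and let $S(T)$ be the sum of $(q_y/q_w)^d$ over its successors $(w,L')$ with $t_w-t_y\le T$. By Proposition \ref{p1}, $S(T)\ll\eta+\eta T+\eta^2T^2$ for all $T\ge0$. So the sum over all successors satisfies
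$$\sum\frac{q_w^{-d}V(t_w)^m}{q_y^{-d}V(t_y)^m}\le\int_0^\infty\frac{m\eta\,S(T)\,dT}{(1+\eta T)^{m+1}}\ll\eta+\frac1m,$$
with a constant independent of $m\ge3$. Fix $m$ large. Since $\eta$ is small, the left side is at most $1/2$. Iterating and summing over $k$ gives $\sum_{\y\in\mathcal S(\tau)}q_y^{-d}V(t_y)^m\le2$. The lemma follows as $V$ is decreasing.
\end{proof}

\subsection{Proof of Theorem \ref{t2}(i)}
Since $s>d-1$, rational hyperplanes are $\HH^f$-null. So it suffices to show that $\HH^f_\infty(D_{\y_0})=0$. By hypothesis there are arbitrarily large $\tau$ with
$$I(\tau)\le c_dG,\qquad G:=g(\tau)+1/\eta(\tau).$$
Take $c_d\le1$. Then $\tau\le I(\tau)/\eta(\tau)\le G^2$, and Lemma \ref{l6} gives
\begin{equation}\label{Z}
Z(\tau)\le2G^me^{mc_dG}.
\end{equation}

Case (1). $g(\tau)\ge G/2$. For $\theta\in D_{\y_0}$ let $x$ be its last best approximation with $q_x\le e^\tau$. Then $x=y_0$, or $x$ belongs to a cycle issued from a state in $\mathcal S(\tau)$. By Proposition \ref{p1}, the sum of $q_x^{-d}$ over all possible $x$ is $\ll\tau^2Z(\tau)$. By (\ref{ball}), $\theta$ is within $\rho(\tau)e^\tau/q_x$ of $\hat x$. That ball is covered by $\ll(e^\tau/q_x)^d$ balls of radius $\rho(\tau)$, and $f(\rho(\tau))=e^{-d\tau-g(\tau)}$. Therefore
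$$\HH^f_\infty(D_{\y_0})\ll G^4Z(\tau)e^{-G/2}.$$

Case (2). $1/\eta(\tau)\ge G/2$. Each $\theta\in D_{\y_0}$ has a cycle which starts at a state in $\mathcal S(\tau)$ and ends at a state $(w,L')$ with $t_w>\tau$. If its length exceeds $G$, use Proposition \ref{p2}. Otherwise apply Lemma \ref{l5} to $(w,L')$ and sum with Proposition \ref{p1}. As $f(r)\le r^s$,
$$\HH^f_\infty(D_{\y_0})\ll G^2Z(\tau)\big(e^{-G/(3d)}+e^{-c_2G/2}\big).$$

Choose $c_d$ with $mc_d<\min\{1/(3d),c_2/2\}$. By (\ref{Z}), both bounds tend to zero as $\tau\to\infty$ along the chosen values. \qed

\section{Proof: infinite measure}

Put $b=5d$. We shall fix a constant $K\ge1$ and then $C_d\ge1$, both depending only on $d$. By the hypothesis of Theorem \ref{t2}(ii), for all large $t$,
\begin{equation}\label{hyp}
g(t)+1/\eta(t)\le I(t)/C_d.
\end{equation}
In particular $I(t)\to\infty$. Since $I(t)=o(t)$, it also follows that $t\eta(t)\to\infty$. So we can define $T(t)$ as the least $T>0$ with
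\begin{equation}\label{T}
T\,\eta(t+bT)=K.
\end{equation}
The function $T(t)$ is non-decreasing and tends to infinity. By (\ref{hyp}),
$$C_dT(t)\le KI(t+bT(t))\le KI(t)+bK\eta(t)T(t),$$
so that for large $t$,
\begin{equation}\label{TI}
T(t)\le2KI(t)/C_d.
\end{equation}

\subsection{Cantor subset construction}
We construct a tree whose nodes are vectors $x\in\Q$ with
\begin{equation}\label{good}
\lambda_1(\widehat\Lambda_x)\ge e^{-T(t_x)}.
\end{equation}

{\em The root.} Take a badly approximable vector in the interior of the given ball $B$. By Lemma \ref{l4}(c), $\lambda_1(\widehat\Lambda_x)$ is bounded away from zero along its best approximations $x$. So there is $x_0\in\Q$, with $t_{x_0}$ as large as we wish, which satisfies (\ref{good}) and $B(\hat x_0,\rho(t_{x_0}))\subset B$.

{\em The children of a node.} Let $x$ be a node. Put
$$T=T(t_x),\qquad\e_x=\e(e^{bT}q_x),\qquad\psi_x(Q)=(\e_x/Q)^{1/d}.$$
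Then $\psi_x(Q)\le\psi(Q)$ for $Q\le e^{bT}q_x$. By (\ref{T}), $\e_x=K/T$ if $d\ge3$, and $\e_x=(K/T)^2$ if $d=2$.

\begin{itemize}
\item {\em Step 1. Planes.} Take every primitive $\alpha\in\Lambda_x$ such that $A=q_x^{1/d}|\alpha|$ and the plane $H=\pi_x^{-1}(\R\alpha)$ satisfy
$$e^{dT}<A\le e^{2dT},\qquad u_H\ge c_1.$$
By (\ref{good}) and Lemma \ref{l2}, each of $\gg T$ dyadic ranges of $A$ contributes $\gg1$ to $\sum_\alpha A^{-d}$. These ranges are the sublevels.

\item {\em Step 2. Points.} Define $R$ by $|H|/R=\psi_x(R)/4$, that is,
$$R=(4^d|H|^d/\e_x)^{1/(d-1)}=q_x(4^dA^d/\e_x)^{1/(d-1)}.$$
The children of $x$ attached to $\alpha$ are the vectors $y\in\Q$ with
$$\pi_x(y)=a\alpha\quad\text{and}\quad aR\le q_y\le2aR\quad\text{for an integer }1\le a\le e^T.$$
\end{itemize}

\begin{proposition}\label{p3}
If $K$ is large enough in terms of $d$, and $t_{x_0}$ is large enough, then for every node $x$ the following hold.
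\begin{itemize}
\item[(a)] Each child $y$ satisfies $2q_x\le q_y\le e^{bT}q_x$, $\lambda_1(\widehat\Lambda_y)\ge e^{-T}$ and
$$|\hat y-\hat x|\le\frac{|H|}{q_xR}=\frac{\psi_x(R)}{4q_x}.$$
In particular $y$ satisfies (\ref{good}).
\item[(b)] No child of $x$ is a child of another node.
\item[(c)] The sum of $q_y^{-d}$ over the children of $x$ is at least $e\,q_x^{-d}$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Since $\e_x\ge T^{-2}$, we have $q_y/q_x\ll T^2e^{(4d+1)T}$, which gives the upper bound for $q_y$. The lower bound is clear, and $|\hat y-\hat x|=a|\alpha|/q_y\le|\alpha|/R$. Once $\e_x<c_1$,
$$(|H|/q_y)^{d-1}\le(|H|/R)^{d-1}<c_1/|H|\le\sigma_H^{d-1}.$$
So the shortest vectors of $\Lambda_y$ lie on $\ell_H$, and
$$\lambda_1(\widehat\Lambda_y)=|H|q_y^{1/d-1}\ge\tfrac14\e_x^{1/d}(2a)^{1/d-1}\ge e^{-T}.$$

(b) By the proof of (a), $y$ determines $\ell_H$, and hence $H$. Suppose $y$ is also a child of $x'\ne x$, with parameter $R'$. Both $R$ and $R'$ are at least $|H|^{d/(d-1)}$, which exceeds $3q_x$ and $3q_{x'}$. As $x,x'$ are independent integer vectors of $H$, (a) gives
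$$|H|\le q_xq_{x'}|\hat x-\hat x'|\le|H|\Big(\frac{q_{x'}}R+\frac{q_x}{R'}\Big)<|H|,$$
a contradiction.

(c) Let $z\in\Z^{d+1}$ satisfy $\pi_x(z)=\alpha$. The children with given $\alpha$ and $a$ are the vectors $az+kx$ with $\gcd(a,k)=1$ and $k$ in an interval of length $aR/q_x$. There are $\gg\varphi(a)R/q_x$ of them, where $\varphi$ is Euler's function. So
$$\sum_yq_y^{-d}\gg\e_xq_x^{-d}\sum_\alpha A^{-d}\sum_{a\le e^T}\frac{\varphi(a)}{a^d}.$$
The last sum is $\gg T$ if $d=2$, and is at least $1$ in general. In both cases the right side is $\gg Kq_x^{-d}$. This fixes $K$.
\end{proof}

{\em The Cantor set.} Let $x_0,x_1,\dots$ now denote an infinite branch of the tree, and let $H_k,R_k$ be the parameters of the passage from $x_k$ to $x_{k+1}$. The numbers $\psi_{x_k}(R_k)$ decrease, and $q_{x_k}$ at least doubles at each step. By Proposition \ref{p3}(a), the points $\hat x_k$ converge to a point $\theta$ with
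\begin{equation}\label{lim}
q_{x_k}|\theta-\hat x_k|\le\tfrac12\psi(R_k),\qquad|\theta-\hat x_k|\le\rho(t_{x_k}).
\end{equation}
Let $\mathcal F_\infty\subset B$ be the compact set of all these limits.

We check that $\mathcal F_\infty\subset D(\psi)$. If $q_{x_k}\le Q\le R_k$, the denominator $q_{x_k}$ does what is needed, by (\ref{lim}). Let $R_k\le Q\le q_y$, where $y=x_{k+1}$. In the coordinates $(\pi_y(z),q_z)$, the lattice $H_k\cap\Z^{d+1}$ has covolume $|H_k|$. By Minkowski's theorem it contains $z\ne0$ with
$$0\le q_z\le Q,\qquad|\pi_y(z)|\le|H_k|/Q\le\tfrac14\psi_{x_k}(Q).$$
The last quantity is less than $1$, so $q_z\ne0$. By (\ref{lim}),
$$|\pi_\theta(z)|\le|\pi_y(z)|+q_y|\theta-\hat y|\le\tfrac14\psi(Q)+\tfrac12\psi(R_{k+1})\le\psi(Q).$$

\subsection{Mass distribution}
Give the root mass $1$, and divide the mass $\mu(x)$ of each node among its children $y$ in proportion to $q_y^{-d}$. This defines a probability measure on the branches. We also write $\mu$ for its image on $\mathcal F_\infty$. From here on, implied constants may depend on $x_0$.

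\subsubsection{Mass of a node}
Let $x_0,\dots,x_k$ be a path from the root, and put $t_i=t_{x_i}$. By Proposition \ref{p3}(c), $\mu(x_k)\ll e^{-k}q_{x_k}^{-d}$. We need a lower bound for $k$.

By the minimality of $T(t_i)$, we have $u\,\eta(t_i+u)\le bK$ for $0\le u\le bT(t_i)$. So on the range $0<u\le t_{i+1}-t_i$,
$$\eta(t_i+u)\le\min\{\eta(t_i),bK/u\},\qquad\text{and}\qquad t_{i+1}-t_i\le bK/\eta(t_{i+1}).$$
Integrating,
$$I(t_{i+1})-I(t_i)\le bK\Big(1+\log\frac{\eta(t_i)}{\eta(t_{i+1})}\Big).$$
Sum over $i$, and use $\eta(t_0)\le1$ and $1/\eta(t_k)\le I(t_k)$. We get
$$I(t_k)\le I(t_0)+bK\big(k+\log I(t_k)\big).$$
Hence $k\ge I(t_k)/(2bK)$ once $t_k$ is large. So every node $y$ with $t_y$ large satisfies
\begin{equation}\label{mass}
\mu(y)\ll q_y^{-d}\exp\Big(-\frac{I(t_y)}{2bK}\Big).
\end{equation}

\subsubsection{Measure of a general ball}
Consider a ball $B(\theta,r)$ with $r=\rho(\tau)$ small, and put $T=T(\tau)$. On each branch whose limit lies in this ball, take the first node $y$ with $t_y\ge\tau$. By (\ref{lim}), $\hat y\in B(\theta,2r)$. The parent $x$ of $y$ has $T(t_x)\le T$, so Proposition \ref{p3}(a) gives
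$$t_y\le\tau+bT,\qquad\lambda_1(\widehat\Lambda_y)\ge e^{-T}.$$
By Proposition \ref{p3}(b), distinct nodes are distinct vectors. So two of the chosen nodes $y,y'$ satisfy
$$|\hat y-\hat y'|\ge\lambda_1(\Lambda_y)/q_{y'}\ge e^{-T}\rho(\tau+bT)\ge re^{-3bT}.$$
By a volume argument there are $\ll e^{3bdT}$ of them. Now (\ref{mass}), (\ref{TI}) and (\ref{hyp}) give
$$\mu(B(\theta,r))\ll r^s\exp\Big(3bdT-\frac{I(\tau)}{2bK}\Big)\le f(r)\exp\Big(\Big(\frac{6bdK+1}{C_d}-\frac1{2bK}\Big)I(\tau)\Big).$$
Take $C_d=4bK(6bdK+1)$. Then $\mu(B(\theta,r))/f(r)\to0$ as $r\to0$, uniformly in $\theta$. It follows that every set of finite $\HH^f$-measure is $\mu$-null. As $\mu(\mathcal F_\infty)=1$ and $\mathcal F_\infty\subset B\cap D(\psi)$, Theorem \ref{t2}(ii) is proved. \qed

\section{Application: logarithmic improvements of Dirichlet's theorem}

For $c,\gamma>0$ let
$$\psi_{c,\gamma}(Q)=c\,Q^{-1/d}(\log eQ)^{-\gamma},\qquad D_{c,\gamma}=D(\psi_{c,\gamma})\cap[0,1]^d.$$
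All these sets have Hausdorff dimension $s$. Put $\gamma_2=1/2$, and $\gamma_d=1/(2d)$ for $d\ge3$.

\begin{theorem}
Let $d\ge2$.
\begin{itemize}
\item[(i)] For every $c>0$, $\HH^s(D_{c,\gamma})=\infty$ if $\gamma<\gamma_d$, and $\HH^s(D_{c,\gamma})=0$ if $\gamma>\gamma_d$.
\item[(ii)] $\HH^s(D_{c,\gamma_d})$ is zero for all small $c$ and infinite for all large $c$.
\item[(iii)] Let $\gamma<\gamma_d$ and $\nu=\gamma/(2\gamma_d)$, and put
$$f_h(r)=r^s\exp\big(-h(\log1/r)^{1-\nu}\big)\quad\text{for }r\le1.$$
Then $\HH^{f_h}(D_{c,\gamma})$ is infinite for all small $h>0$ and zero for all large $h$.
\end{itemize}
\end{theorem}

\begin{proof}
For any $\gamma$ put $\nu=\gamma/(2\gamma_d)$. Then $\eta(t)=a(1+t)^{-\nu}$, where $a=c$ if $d=2$ and $a=c^d$ if $d\ge3$. So $\eta(t)I(t)$ tends to $\infty$, $2a^2$ or $0$ according as $\nu<1/2$, $\nu=1/2$ or $\nu>1/2$. Theorem \ref{t2} gives (i) and (ii).

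In (iii) we have $g(t)=h((1+1/d)t)^{1-\nu}$ and $1/\eta(t)=o(g(t))$. Hence
$$\Gamma(\psi_{c,\gamma},f_h)=\frac{a}{h(1-\nu)(1+1/d)^{1-\nu}},$$
and Theorem \ref{t2} applies again.
\end{proof}

\end{document}
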